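\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\pist}{\pi_{\rm st}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Quantum groups are canonical quantisations]{Quantum groups and quantum Schubert cells are canonical deformation quantisations}
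\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A standard complex semisimple Poisson Lie group $(G,\pist)$ has two quantisations of different origins: the quantised coordinate ring $\cO_q(G)$ of Drinfeld and Jimbo, and the canonical quantisation given by Kontsevich's formality theorem. We prove that they are isomorphic, with $q=e^\hbar$ exactly. We prove the same for quantum Schubert cells and for quantum matrices of every size.

These results are applications of a general criterion. On a smooth affine Poisson variety with torsion Picard group, whose torus orbits of symplectic leaves are finite in number and satisfy a positivity condition, a torus equivariant quantisation is the canonical one as soon as it contains enough $q$-commuting elements.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected complex semisimple group and $\pist$ its standard multiplicative Poisson structure. The matrix coefficients of the Drinfeld--Jimbo algebra \cite{Dr}, with $q=e^\hbar$, span a quantisation $\cO_\hbar(G)$ of $(G,\pist)$. From it one obtains a quantisation $\cO_\hbar(X_w)$ of each Schubert cell $X_w=BwB/B$, the quantum Schubert cell \cite{DP,Jo,Ya}. The algebras of quantum matrices are the best known examples.

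On the other hand, Kontsevich's formality theorem \cite{K1}, in the algebraic form developed in \cite{K2,Ye1}, attaches a {\it canonical quantisation} to every smooth affine Poisson variety. It is natural to ask whether it recovers the quantum groups. This cannot be read off Kontsevich's formula, which is a sum over graphs weighted by integrals that evaluate to multiple zeta values \cite{BPP}. Nor is it a formal consequence of having the same semiclassical limit, since $q=e^{\hbar+\hbar^3}$ gives the same limit as $q=e^\hbar$.

Few canonical quantisations have been identified. Constant and linear brackets are treated in \cite{K1}. Lindberg and Pym showed by Hodge theory that a log-canonical bracket is quantised by exponentiating its coefficients (see \cite{MPS2}). Building on this, Matviichuk, Pym and Schedler \cite{MPS2} identified the canonical quantisations of a large class of quadratic deformations of log-canonical brackets, and so verified for that class the convergence conjecture of \cite{K2}. Their method, like the related Poisson deformation theory of \cite{LMa}, degenerates a bracket on a polynomial ring to its log-canonical part. To our knowledge the question for semisimple groups has remained open.

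Our main result, Theorem \ref{thm-main}, answers it: {\it $\cO_\hbar(G)$, the algebras $\cO_\hbar(X_w)$, and the algebras of quantum matrices are the canonical quantisations of their semiclassical limits.} In particular, the canonical quantisation of $(G,\pist)$ is a topological Hopf algebra. For matrices the result can be stated concretely: after rescaling, the matrix entries satisfy the quantum matrix relations with $q=e^\hbar$ for Kontsevich's star product (Corollary \ref{cor-matrices}).

\subsection{A criterion for a quantisation to be canonical}

We compute no graph weights. We use only that canonical quantisation is a bijection on equivalence classes which commutes with \'etale maps and with rescalings of $\hbar$. Our results therefore hold for every quantisation procedure with these properties.

Applied to the squaring map of a torus, these properties force a log-canonical bracket to be quantised by the quantum torus with exponentiated coefficients. Suppose now that a quantisation $\cA$ of $(X,\pi)$ contains $\dim X$ elements which commute up to powers of $e^\hbar$ and are algebraically independent modulo $\hbar$. These define an \'etale map from an open subset $U\subset X$ to a torus, so $\cA$ agrees with the canonical quantisation over $U$. If the two differ over $X$, their first difference is a non-zero class in the kernel of the restriction map
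$$
H^2_\pi(X)\longrightarrow H^2_\pi(U)
$$
on Poisson cohomology. When a torus $T$ acts on $\cA$, this class is $T$-invariant.

\subsection{Poisson cohomology and attracting $T$-leaves}

The second ingredient, Theorem \ref{thm-inj}, is a geometric condition under which the kernel has no non-zero $T$-invariant element. We require finitely many $T$-orbits of symplectic leaves, or {\it $T$-leaves}. At each point of a non-open $T$-leaf, we require a combination of Hamiltonian vector fields and generators of $T$ which vanishes there and contracts the normal directions. Such a $T$-leaf does not contribute to invariant Poisson cohomology. This is analogous to the vanishing of the contributions of non-characteristic leaves for log symplectic manifolds \cite{MPS1}. On the open $T$-leaf the problem reduces to de Rham cohomology, where the kernel is spanned by classes of divisors. For $G$ and $X_w$, the $T$-leaves are transverse intersections of two orbits of Borel subgroups, and the contracting vector fields come from the stabilisers.

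We do not treat the non-standard Belavin--Drinfeld structures or the dual Poisson Lie group, and the isomorphisms we obtain are not explicit.

\medskip

In $\S$\ref{sec-quant} we discuss quantisation maps and settle the case of tori. The cohomological theorem is proved in $\S$\ref{sec-coh}, and the criterion in $\S$\ref{sec-crit}. Its geometric hypotheses are checked for the standard Poisson structures in $\S$\ref{sec-std}, and its algebraic hypotheses in $\S$\ref{sec-main}.

\subsection{Notation}

Varieties are complex and tensor fields are algebraic. Unless stated otherwise, $X$ is a smooth irreducible affine variety, $\cO(X)$ is its coordinate ring, and $\XX^p(X)$ is its space of $p$-vector fields. For a Poisson structure $\pi$, we write $H^\bullet_\pi(X)$ for the cohomology of $(\XX^\bullet(X),[\pi,\cdot\,])$. If a Lie algebra acts on $X$, the vector field of an element $y$ is $y_X$. On a group, $y^L$ and $y^R$ are the left and right invariant tensor fields with value $y$ at the identity. Sheaves and hypercohomology $\IH$ refer to the Zariski topology.

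\section{Formal Poisson structures and quantisation maps}\label{sec-quant}

In this section we state the properties of canonical quantisation that we need, and deduce its value on log-canonical tori.

\subsection{Quantisation maps}

A {\it formal Poisson structure} on $X$ is an element $\alpha\in\hbar\XX^2(X)[[\hbar]]$ with $[\alpha,\alpha]=0$. Let $P(X)$ be the set of orbits of formal Poisson structures under the gauge group $\exp(\hbar\XX^1(X)[[\hbar]])$.

A {\it quantisation} of $X$ is a flat, $\hbar$-adically complete $\IC[[\hbar]]$-algebra $\cA$ with an isomorphism $\cA/\hbar\cA\cong\cO(X)$. It is a quantisation {\it of $\pi$} if $\hbar^{-1}(ab-ba)$ reduces to the bracket of $\pi$. An {\it equivalence} of quantisations is an isomorphism inducing the identity on $\cO(X)$, and $D(X)$ is the set of equivalence classes. Each class is represented by a bidifferential star product on $\cO(X)[[\hbar]]$, unique up to differential gauge equivalence \cite{Ye2}.

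Polyvector fields and polydifferential operators pull back along an \'etale map $f:X'\to X$ of smooth irreducible affine varieties. This gives maps $f^*:P(X)\to P(X')$ and $f^*:D(X)\to D(X')$.

\begin{defn}
A {\it quantisation map} is a family of bijections $Q:P(X)\to D(X)$, one for each $X$, such that
\begin{enumerate}
\item[(Q1)] if $\alpha=\hbar\pi+O(\hbar^2)$, then $Q(\alpha)$ is the class of a quantisation of $\pi$;
\item[(Q2)] $Q$ commutes with pullback along \'etale maps;
\item[(Q3)] $Q$ commutes with the substitutions $\hbar\mapsto c\hbar$, $c\in\IC^*$.
\end{enumerate}
\end{defn}

\begin{thm}[Kontsevich \cite{K1,K2}, Yekutieli \cite{Ye1}]\label{thm-KY}
Kontsevich's formality morphism induces a quantisation map.
\end{thm}

Bijectivity, (Q1) and (Q2) are \cite[Theorem 0.1]{Ye1}, after multiplying $\alpha$ by a constant to match our normalisation. Property (Q3) holds because the map is induced by $L_\infty$-morphisms in which $\hbar$ does not occur. For this $Q$, the class $Q(\hbar\pi)$ is the {\it canonical quantisation} of $(X,\pi)$. On a vector space the construction can be carried out with linear coordinates at every point, and it then returns the explicit star product of \cite{K1}. We use this last fact only in Corollary \ref{cor-matrices}.

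From now on $Q$ is an arbitrary quantisation map. The following standard lemma allows one to recognise pullbacks.

\begin{lem}\label{lem-etale}
Let $f:X'\to X$ be \'etale, and let $\cA$, $\cA'$ be quantisations of $X$, $X'$. If $f^*:\cO(X)\to\cO(X')$ lifts to a $\IC[[\hbar]]$-algebra morphism $\cA\to\cA'$, then $[\cA']=f^*[\cA]$.
\end{lem}
\begin{proof}
Regard $R=\cO(X)$ as a subalgebra of $R'=\cO(X')$. The restriction of Hochschild cochains $C^\bullet(R',R')\to C^\bullet(R,R')$ is surjective. It is a quasi-isomorphism, since by the Hochschild--Kostant--Rosenberg theorem both sides have cohomology $R'\otimes_R\XX^\bullet(X)$. Hence its kernel is acyclic.

Represent $\cA$ by a star product on $R[[\hbar]]$, and identify $\cA'$ with $R'[[\hbar]]$ as a module so that the given morphism is the inclusion. The product of $\cA'$ and the pullback of the star product then agree on $R[[\hbar]]$. If they agree on $R'[[\hbar]]$ modulo $\hbar^k$, their difference in order $k$ is a $2$-cocycle vanishing on $R\times R$. It is therefore the coboundary of a linear map $\phi$ vanishing on $R$. After transporting one product by $1\pm\hbar^k\phi$, the two agree modulo $\hbar^{k+1}$ and still agree on $R[[\hbar]]$. These corrections converge to an equivalence.
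\end{proof}

\subsection{The first deviation of a formal Poisson structure}

Fix a Poisson structure $\pi$ on $X$, and consider formal Poisson structures of the form
\begin{equation}\label{eq-dev}
\alpha=\hbar\pi+\hbar^k\gamma+O(\hbar^{k+1}),\qquad k\geq2 .
\end{equation}
The equation $[\alpha,\alpha]=0$ gives $[\pi,\gamma]=0$.

\begin{lem}\label{lem-dev}
1) If $\alpha$ and $\alpha'$ are gauge equivalent and of the form \eqref{eq-dev} with the same $k$, then $[\gamma]=[\gamma']$ in $H^2_\pi(X)$.

2) A formal Poisson structure $\hbar\pi+O(\hbar^2)$ is gauge equivalent either to $\hbar\pi$, or to one of the form \eqref{eq-dev} with $[\gamma]\neq0$.
\end{lem}
\begin{proof}
1) Let $\alpha'=g\cdot\alpha$ with $g=\exp(\hbar^jv+O(\hbar^{j+1}))$. If $j<k-1$, the coefficient of $\hbar^{j+1}$ gives $[v,\pi]=0$. Then $\exp(\hbar^jv)\cdot\alpha$ is of the form \eqref{eq-dev} with the same $\gamma$, and replacing $\alpha$ by it increases $j$. So we may assume $j=k-1$, and then $\gamma'=\gamma+[v,\pi]$.

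2) If $[\gamma]=0$, a gauge transformation $\exp(\hbar^{k-1}v)$ brings $\alpha$ to the form $\hbar\pi+O(\hbar^{k+1})$. If this can be repeated for all $k$, the product of these transformations converges and sends $\alpha$ to $\hbar\pi$.
\end{proof}

In the second case of 2), we call $[\gamma]$ the {\it first deviation} of $\alpha$. If a torus $T$ acts on $(X,\pi)$ and fixes the class of $\alpha$ in $P(X)$, then $T$ fixes the first deviation by 1). As $\XX^\bullet(X)$ is a rational $T$-module, the first deviation then has a $T$-invariant representative.

\subsection{Log-canonical tori}

Let $S=(\IC^*)^n$, with coordinates $z_i$, and let $\lambda$ be a skew-symmetric complex $n\times n$ matrix. Let $\pi_\lambda$ be the Poisson structure $\{z_i,z_j\}=\lambda_{ij}z_iz_j$. It is quantised by the quantum torus $\cT_\lambda=\cO(S)[[\hbar]]$, with product
$$
z^a\star z^b=e^{\hbar\lambda(a,b)/2}z^{a+b},\qquad a,b\in\mathbb{Z}^n .
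$$
For the canonical quantisation, the next statement is the result of Lindberg and Pym mentioned in the introduction. We give a short proof from (Q1)--(Q3).

\begin{pro}\label{pro-torus}
One has $Q(\hbar\pi_\lambda)=[\cT_\lambda]$.
\end{pro}
\begin{proof}
Let $\alpha$ represent $Q^{-1}[\cT_\lambda]$. By (Q1), $\alpha=\hbar\pi_\lambda+O(\hbar^2)$. Suppose that $\alpha$ is of the form \eqref{eq-dev} with $[\gamma]\neq0$. Translations of $S$ lift to automorphisms of $\cT_\lambda$, so they fix the class of $\alpha$ by Lemma \ref{lem-etale} and (Q2). Thus $[\gamma]$ is represented by a translation invariant bivector field.

Let $m:S\to S$ be the squaring map. It is \'etale, and $m^*$ multiplies invariant bivector fields by $1/4$. The map $z^a\mapsto z^{2a}$ is a morphism $\cT_\lambda\to\cT_{\lambda/4}$, so $m^*[\cT_\lambda]=[\cT_{\lambda/4}]$. Since $\cT_{\lambda/4}$ is obtained from $\cT_\lambda$ by $\hbar\mapsto\hbar/4$, properties (Q2) and (Q3) show that $m^*\alpha$ is gauge equivalent to $\alpha(\hbar/4)$. Lemma \ref{lem-dev}, applied to $\pi_\lambda/4$, gives $4^{-1}[\gamma]=4^{-k}[\gamma]$. This contradicts $k\geq2$.
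\end{proof}

\section{Poisson cohomology of varieties with attracting $T$-leaves}\label{sec-coh}

Throughout this section, an algebraic torus $T$ with Lie algebra $\ft$ acts on $(X,\pi)$ by Poisson automorphisms.

\subsection{Attracting $T$-leaves}

The vector bundle $A=T^*X\oplus(X\times\ft)$ is a Lie algebroid with anchor
$$
\rho(\xi,h)=\pi^\sharp(\xi)+h_X .
$$
Its bracket is the Koszul bracket on $1$-forms, with $[h,\xi]=L_{h_X}\xi$ and $[h,h']=0$ for constant $h,h'\in\ft$. Let $\cC=(\wedge^\bullet A^*,d)$ be its Chevalley--Eilenberg complex of sheaves. For a $T$-stable affine open subset $U$, extension by zero on $\ft$ and restriction to $T^*X$ are morphisms of complexes
\begin{equation}\label{eq-chain}
\XX^\bullet(U)^T\longrightarrow\Gamma(U,\cC)\longrightarrow\XX^\bullet(U),
\end{equation}
whose composition is the inclusion.

Let $W_d$ be the locus where $\rho$ has rank $d$. We say that $X$ has {\it finitely many $T$-leaves} if each non-empty $W_d$ is smooth and $T_xW_d=\rho(A_x)$ for all $x\in W_d$. In that case, for $x\in W_d$, put
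$$
\fk_x=\ker\rho_x,\qquad N_x=T_xX/T_xW_d .
$$
Given $s\in\fk_x$, extend it to a local section of $A$. The vector field $\rho(s)$ vanishes at $x$ and is tangent to $W_d$, so $v\mapsto[\rho(s),v](x)$ induces an endomorphism $\nu(s)$ of $N_x$. A different extension changes $[\rho(s),v](x)$ by an element of $\rho(A_x)$, so $\nu(s)$ is well defined.

\begin{defn}
We say that $(X,\pi)$ has {\it attracting $T$-leaves} if it has finitely many $T$-leaves and, for every $x$ with $N_x\neq0$, there is an $s\in\fk_x$ such that all eigenvalues of $\nu(s)$ have positive real part.
\end{defn}

This condition is unchanged when $\pi$ is multiplied by a non-zero constant. The rest of this section proves the following

\begin{thm}\label{thm-inj}
Assume that $(X,\pi)$ has attracting $T$-leaves and that $\Pic(X)$ is a torsion group. Then for any non-empty $T$-stable affine open subset $U$, the restriction map $H^2_\pi(X)^T\to H^2_\pi(U)$ is injective.
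\end{thm}

We assume from now on that the $T$-leaves are attracting. The algebroid $A$ restricts to each $W=W_d$, and the spaces $\fk_x$ form a subbundle $\fk$ of $A|_W$. The conormal bundle $N^*\subset T^*X|_W$ is contained in $\fk$.

\begin{lem}\label{lem-weights}
Let $s$ be a local section of $\fk$. Then $[s,\cdot\,]$ is an $\cO_W$-linear endomorphism of $A|_W$. It maps $A|_W$ into $\fk$, maps $\fk$ into $N^*$, and acts on $N^*$ by $-\nu(s)^*$.
\end{lem}
\begin{proof}
The linearity and the first inclusion follow from $\rho(s)=0$. Let $s'$ be another section of $\fk$. Every $1$-cocycle $c$ of $\cC$ satisfies
$$
c([s,s'])=\rho(s)c(s')-\rho(s')c(s)=0 .
$$
The constant elements of $\ft^*$ are $1$-cocycles, and so are the vector fields $h_X$, by \eqref{eq-chain}. Hence $[s,s']=(\xi,0)$, where $\xi$ annihilates every $h_X$. Since also $\pi^\sharp(\xi)=0$, the covector $\xi$ annihilates $\rho(A)=TW$.

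Finally, extend $s$ to a section $\eta+\sum f_jh_j$ of $A$, with $\eta$ a $1$-form and $h_j\in\ft$ constant. If $g$ is a function vanishing on $W$, then $\pi^\sharp(dg)$ and $(h_j)_X(g)$ vanish on $W$. Thus along $W$,
$$
[s,dg]=d\big(\pi^\sharp(\eta)g\big)+\textstyle\sum f_j\,d\big((h_j)_Xg\big)=d\big(\rho(s)g\big),
$$
which is the last assertion.
\end{proof}

\subsection{Removing the non-open $T$-leaves}

\begin{lem}\label{lem-remove}
Let $d<\dim X$, let $Y$ be the open subset where $\rho$ has rank at least $d$, and let $W=W_d$, which is closed in $Y$. Then $\IH^\bullet(Y,\cC)\to\IH^\bullet(Y\setminus W,\cC)$ is an isomorphism.
\end{lem}
\begin{proof}
Let $c\geq1$ be the codimension of $W$. As $W$ is smooth, the only non-zero local cohomology sheaf of $\cO_Y$ along $W$ is $M=\cH^c_W(\cO_Y)$. The algebroid $A$ acts on $M$ through the anchor, and
$$
\IH^\bullet_W(Y,\cC)=\IH^{\bullet-c}(Y,\wedge^\bullet A^*\otimes M).
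$$
We show that the complex $\wedge^\bullet A^*\otimes M$ is exact.

The ideal $I$ of $W$ is preserved by $\rho(A)$. The annihilators of the powers of $I$ therefore form an exhaustive filtration of $M$ by $A$-submodules, with quotients $E_k=S^kN\otimes\det N$, $k\geq0$. It suffices to show that the complex $\wedge^\bullet A^*|_W\otimes E_k$ has exact stalks at every closed point $x\in W$.

Choose a section $s$ of $\fk$ near $x$ such that the eigenvalues $\nu_1,\ldots,\nu_c$ of $\nu(s(x))$ have positive real part. The Lie derivative $L_s=d\iota_s+\iota_sd$ is $\cO_W$-linear, because $\rho(s)=0$. By Lemma \ref{lem-weights}, each of its eigenvalues on $A_x^*$ is $0$ or one of the $\nu_i$. Hence each of its eigenvalues on the fibre of $\wedge^pA^*\otimes E_k$ at $x$ is a sum of at least $c$ of the $\nu_i$, and is non-zero. So $L_s$ is an automorphism of the complex of stalks at $x$. As it is homotopic to zero, this complex is exact.
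\end{proof}

\subsection{The open $T$-leaf}

Let $X^\circ=W_{\dim X}$. It is a dense open subset, on which $\rho$ is surjective.

\begin{lem}\label{lem-open}
If $\Pic(X)$ is a torsion group, then $\IH^2(X^\circ,\cC)\to\IH^2(V,\cC)$ is injective for every non-empty open subset $V\subset X^\circ$.
\end{lem}
\begin{proof}
Put $Z=X^\circ\setminus V$. We must show that $\IH^2_Z(X^\circ,\cC)\to\IH^2(X^\circ,\cC)$ is zero.

First, let $E$ be a vector bundle on $X^\circ$ with a flat algebraic connection $\nabla$. We claim that
\begin{equation}\label{eq-low}
\IH^0_Z(X^\circ,\Omega^\bullet\otimes E)=\IH^1_Z(X^\circ,\Omega^\bullet\otimes E)=0 .
\end{equation}
A vector bundle has no non-zero section supported on $Z$. So the first group vanishes, and the second consists of the flat sections of $\cH^1_Z(E)$. Such a section is locally represented by a rational section $e$ of $E$ with $\nabla e$ regular. Differentiating transversally to a polar divisor raises the order of the pole, so $e$ is regular. This proves \eqref{eq-low}.

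On $X^\circ$ one has $N=0$, so $\fk$ is an abelian ideal of $A$ by Lemma \ref{lem-weights}, and it inherits a flat connection. Let $F_j\subset\cC$ consist of the cochains which vanish when $j+1$ of their arguments lie in $\fk$. As $\fk$ is an abelian ideal with zero anchor, the $F_j$ form a finite increasing filtration by subcomplexes, and
$$
F_0=\Omega^\bullet,\qquad F_j/F_{j-1}\cong(\Omega^\bullet\otimes\wedge^j\fk^*)[-j].
$$
By \eqref{eq-low}, $\IH^2_Z(X^\circ,F_j/F_{j-1})=0$ for $j\geq1$. Thus $\IH^2_Z(X^\circ,\Omega^\bullet)\to\IH^2_Z(X^\circ,\cC)$ is surjective.

It remains to see that $\IH^2_Z(X^\circ,\Omega^\bullet)\to\IH^2(X^\circ,\Omega^\bullet)$ is zero. By Grothendieck's comparison theorem \cite{Gr}, this is the map $H^2(X^\circ,V;\IC)\to H^2(X^\circ;\IC)$. Its image is spanned by the first Chern classes of the divisorial components of $Z$. These vanish, since $\Pic(X^\circ)$ is a quotient of $\Pic(X)$.
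\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-inj}]
Applying Lemma \ref{lem-remove} for $d=0,1,\ldots,\dim X-1$ gives $\IH^2(X,\cC)\cong\IH^2(X^\circ,\cC)$. By Lemma \ref{lem-open} with $V=U\cap X^\circ$, the map $\IH^2(X,\cC)\to\IH^2(U,\cC)$ is then injective. As $X$ and $U$ are affine, both groups are computed by global sections.

Let $\gamma\in\XX^2(X)^T$ be a cocycle which is exact on $U$. Taking the invariant component of a primitive shows that it is exact in $\XX^\bullet(U)^T$, hence in $\Gamma(U,\cC)$ by \eqref{eq-chain}. It is therefore exact in $\Gamma(X,\cC)$, and by \eqref{eq-chain} again it is exact in $\XX^\bullet(X)$.
\end{proof}

\section{A criterion for a quantisation to be canonical}\label{sec-crit}

We now combine Proposition \ref{pro-torus} and Theorem \ref{thm-inj}.

\begin{thm}\label{thm-crit}
Let $(X,\pi)$ be a smooth irreducible affine Poisson variety of dimension $n$, with attracting $T$-leaves and torsion Picard group. Let $\cA$ be a quantisation of $\pi$ such that
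\begin{enumerate}
\item[(a)] the action of each $t\in T$ on $\cO(X)$ lifts to a $\IC[[\hbar]]$-algebra automorphism of $\cA$;
\item[(b)] there are $Y_1,\ldots,Y_n\in\cA$ and $\lambda_{ij}\in\IC$ with $Y_iY_j=e^{\hbar\lambda_{ij}}Y_jY_i$, such that the reductions $y_i\in\cO(X)$ of the $Y_i$ are algebraically independent $T$-eigenvectors.
\end{enumerate}
Then $[\cA]=Q(\hbar\pi)$ for every quantisation map $Q$.
\end{thm}
\begin{proof}
Let $U$ be the locus where the section $y_1\cdots y_n\,dy_1\wedge\cdots\wedge dy_n$ of the canonical bundle does not vanish. It is a non-empty $T$-stable affine open subset, and $y=(y_1,\ldots,y_n):U\to S$ is \'etale. By (b), $\{y_i,y_j\}=\lambda_{ij}y_iy_j$, so $\pi|_U=y^*\pi_\lambda$.

Represent $\cA$ by a star product, and let $\cA_U$ be its restriction to $U$. The $Y_i$ are invertible in $\cA_U$, since $\cA_U$ is complete and they are invertible modulo $\hbar$. Hence $z_i\mapsto Y_i$ defines a morphism $\cT_\lambda\to\cA_U$ lifting $y^*$. By Lemma \ref{lem-etale}, Proposition \ref{pro-torus} and (Q2),
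\begin{equation}\label{eq-onU}
[\cA_U]=y^*[\cT_\lambda]=y^*Q(\hbar\pi_\lambda)=Q(\hbar\pi|_U).
\end{equation}

Let $\alpha$ represent $Q^{-1}[\cA]$, so that $\alpha=\hbar\pi+O(\hbar^2)$ by (Q1). Suppose that $\alpha$ is not gauge equivalent to $\hbar\pi$, and let $[\gamma]\neq0$ be its first deviation. By (a), Lemma \ref{lem-etale} and (Q2), the class of $\alpha$ is fixed by $T$, so $[\gamma]\in H^2_\pi(X)^T$. By \eqref{eq-onU}, (Q2) and the injectivity of $Q$, the restriction $\alpha|_U$ is gauge equivalent to $\hbar\pi|_U$. Lemma \ref{lem-dev} then gives $[\gamma]|_U=0$, contradicting Theorem \ref{thm-inj}.
\end{proof}

\section{The $T$-leaves of the standard Poisson structures}\label{sec-std}

The $T$-leaves of the Poisson varieties in this section are known \cite{HKKR,GY}, and their description by two transverse families of orbits is developed in general in \cite{LMo}. We rederive it in a form which shows that they are attracting.

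\subsection{Standard Poisson structures}

Let $G$ be a connected complex semisimple group, $B=B_+$ and $B_-$ opposite Borel subgroups, $H=B_+\cap B_-$, and $N_\pm$ the unipotent radicals. Write $\fg,\fb_\pm,\fh,\fn_\pm$ for the Lie algebras, and $\xi=\xi_++\xi_0+\xi_-$ for the triangular decomposition of $\xi\in\fg$. We identify $\fg^*$ with $\fg$ by a non-degenerate invariant symmetric form. Up to a non-zero constant, which plays no role in this section, one has $\pist=r^L-r^R$, where $r\in\fn_+\wedge\fn_-$ corresponds to the operator $R\xi=\xi_+-\xi_-$.

The projection of $\pist$ to $G/B$ is the Poisson structure $-r_{G/B}$. Each Schubert cell $X_w=BwB/B$, for $w$ in the Weyl group, is a Poisson subvariety, and we denote its Poisson structure by $\pi_w$.

We will use the linear isomorphism
\begin{equation}\label{eq-ypm}
\fg\oplus\fh\to\fb_+\oplus\fb_-,\qquad(\xi,h)\mapsto(y_+,y_-),\qquad y_\pm=R\xi\pm\xi+h,
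\end{equation}
for which $y_+-y_-=2\xi$, and the following observation.

\begin{lem}\label{lem-freeze}
Let an algebraic group act on a smooth variety $Y$, let $O$ be the orbit of $x$, and let $y$ be a regular function near $x$ with values in the Lie algebra. If the vector field $p\mapsto y(p)_Y(p)$ vanishes at $x$, then it acts on $T_xY/T_xO$ in the same way as the vector field of the constant element $y(x)$.
\end{lem}
\begin{proof}
The difference of the two vector fields is $\sum f_j(e_j)_Y$, with $e_j$ constant and $f_j(x)=0$. Its linear part at $x$ takes values in $T_xO$.
\end{proof}

\subsection{The group $G$}

\begin{pro}\label{pro-G}
Let $T=H\times H$ act on $G$ by left and right translations. Then $(G,\pist)$ has attracting $T$-leaves.
\end{pro}
\begin{proof}
An element of $A_g$ consists of $h,h'\in\fh$ and a covector, whose left and right trivialisations are $\xi$ and $\xi'=\Ad_g\xi$. Define $y_\pm$ from $(\xi,h)$ and $y'_\pm$ from $(\xi',h')$ by \eqref{eq-ypm}. Since $\xi^L=(\xi')^R$ at $g$, the anchor is
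\begin{equation}\label{eq-anchorG}
(R\xi+h)^L-(R\xi'+h')^R=y_+^L-(y'_+)^R=y_-^L-(y'_-)^R .
\end{equation}
Conversely, for $y_\pm,y'_\pm\in\fb_\pm$, the last equality holds at $g$ exactly when $y'_+-y'_-=\Ad_g(y_+-y_-)$. Thus $A_g$ is the fibre product over $T_gG$ of the infinitesimal actions of $B_+\times B_+$ and $B_-\times B_-$.

Let $O_\pm=B_\pm gB_\pm$. These orbits are transverse, as $\fb_++\fb_-=\fg$, and the image of the anchor is $T_g(O_+\cap O_-)$. There are finitely many intersections $O_+\cap O_-$. They are smooth, and the boundary of each lies in a union of such intersections of smaller dimension. So $G$ has finitely many $T$-leaves. Moreover,
$$
N_g=T_gG/T_gO_+\oplus T_gG/T_gO_-,
$$
and $\fk_g$ is the direct sum of the stabilisers of $g$ in $\fb_+\oplus\fb_+$ and in $\fb_-\oplus\fb_-$. By \eqref{eq-anchorG} and Lemma \ref{lem-freeze}, an element of $\fk_g$ acts on each summand of $N_g$ through the corresponding stabiliser.

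It remains to find in each stabiliser an element with positive eigenvalues on its summand. For $O_+$, we may move $g$ within $O_+$ and assume that it normalises $H$. The stabiliser then contains the pairs $(y,\Ad_gy)$, $y\in\fh$. The normal space is $\fg/(\fb_++\Ad_g^{-1}\fb_+)$, whose $\fh$-weights are negative roots. So one of $\pm y$ will do, where $y$ takes the value $1$ on every simple root. For $O_-$ the argument is the same, with positive roots.
\end{proof}

\subsection{Schubert cells}

\begin{pro}\label{pro-Xw}
For $T=H$ and every $w$, the Poisson variety $(X_w,\pi_w)$ has attracting $T$-leaves.
\end{pro}
\begin{proof}
We first work on $Y=G/B$, with the Poisson structure $r_Y$. Let $\fb_x$ be the stabiliser of $x\in Y$ and $\fn_x$ its nilradical, so that $T^*_xY=\fn_x$. For $\xi\in\fn_x$ and $h\in\fh$, the anchor is
$$
(R\xi+h)_Y(x)=(y_+)_Y(x)=(y_-)_Y(x).
$$
By \eqref{eq-ypm}, $A_x$ is identified with the pairs $(y_+,y_-)\in\fb_+\oplus\fb_-$ such that $y_+-y_-\in\fn_x$.

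Two Borel subalgebras contain a common Cartan subalgebra, so $\fb_x=(\fb_x\cap\fb_+)+\fn_x$. Hence any pair with $y_+-y_-\in\fb_x$ can be moved into $A_x$ by adding to $y_+$ an element of $\fb_x\cap\fb_+$. It follows that the image of the anchor is $T_x(B_+x)\cap T_x(B_-x)$, and that every $y_-\in\fb_x\cap\fb_-$ is the second component of an element of $\fk_x$.

Now let $x\in X_w$. Since $X_w$ is a Poisson subvariety, the algebroid of $X_w$ is a quotient of the restriction of the algebroid of $Y$, compatibly with the anchors. The orbits of $B_-$ are finite in number and transverse to $X_w$. So $X_w$ has finitely many $T$-leaves, and $N_x\cong T_xY/T_x(B_-x)$. By Lemma \ref{lem-freeze}, an element of $\fk_x$ acts on $N_x$ through its component $y_-$. Moving $x$ within its $B_-$-orbit to an $H$-fixed point, this normal space becomes $\fg/(\fb_-+\fb_x)$. Its $\fh$-weights are positive roots, and we conclude as in Proposition \ref{pro-G}.
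\end{proof}

\section{Quantum groups, quantum Schubert cells and quantum matrices}\label{sec-main}

We recall the three families of quantum algebras, and then prove the main theorem. We put $q=e^\hbar$, and normalise $\pist$ to be the semiclassical limit of $\cO_\hbar(G)$.

\subsection{Quantised coordinate rings and quantum minors}

Assume first that $G$ is simply connected. For a dominant weight $\lambda$, let $V_\hbar(\lambda)$ be the $U_\hbar(\fg)$-module, free over $\IC[[\hbar]]$, which deforms the simple module $V(\lambda)$. The algebra $\cO_\hbar(G)$ is the $\hbar$-adic completion of the span of the matrix coefficients of these modules. It is a quantisation of $(G,\pist)$ \cite{Dr}, and $H\times H$ acts on it through its grading by left and right weights. For a central subgroup $Z$, the algebra $\cO_\hbar(G/Z)$ is the subalgebra of $Z$-invariants.

For Weyl group elements $u,v$, the {\it quantum minor} $\Delta_{u\lambda,v\lambda}$ is the matrix coefficient of $V_\hbar(\lambda)$ whose row and column are extremal vectors of weights $u\lambda$ and $v\lambda$. We denote its reduction modulo $\hbar$ by $\bar\Delta_{u\lambda,v\lambda}$. We use the following result of Berenstein and Zelevinsky \cite[Theorem 10.2]{BZ}: if $\lambda,\mu$ are dominant, $l(u'u)=l(u')+l(u)$ and $l(v'v)=l(v')+l(v)$, then
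\begin{equation}\label{eq-BZ}
\Delta_{u'u\lambda,\,v'\lambda}\;\Delta_{u'\mu,\,v'v\mu}=q^c\,\Delta_{u'\mu,\,v'v\mu}\;\Delta_{u'u\lambda,\,v'\lambda}\qquad\text{for some }c\in\mathbb{Q}.
\end{equation}

Let $\omega_i$ be the fundamental weights and $\delta$ their sum. Given a reduced word $w=s_{i_1}\cdots s_{i_l}$, put $w_k=s_{i_1}\cdots s_{i_k}$ and
$$
p(t)=\exp(t_1f_{i_1})\cdots\exp(t_lf_{i_l})\in N_-,\qquad t\in\IC^l,
$$
where the $f_i$ are the negative Chevalley generators.

\begin{lem}\label{lem-indep}
The polynomials $\bar\Delta_{w_k\delta,\delta}(p(t))$, $1\leq k\leq l$, are algebraically independent.
\end{lem}
\begin{proof}
Fix $k$. For $0\leq j\leq k$ let $\mu_j=s_{i_{j+1}}\cdots s_{i_k}\delta$, and let $\phi_j$ be a non-zero linear form on $V(\delta)$ vanishing on all weight spaces but that of $\mu_j$. For $j\geq1$, the $\alpha_{i_j}$-string of weights through $\mu_{j-1}$ runs from $\mu_{j-1}$ up to $\mu_j=\mu_{j-1}+a_j\alpha_{i_j}$, where $a_j=\langle\mu_j,\alpha_{i_j}^\vee\rangle$. So $\phi_{j-1}\circ f_{i_j}^a$ is zero for $a>a_j$, and is a non-zero multiple of $\phi_j$ for $a=a_j$. Also $\phi_k\circ f_i=0$ for all $i$.

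Hence the lexicographically largest monomial of the $k$-th polynomial is $t_1^{a_1}\cdots t_k^{a_k}$, with $a_k=1$. The exponent vectors of these $l$ monomials are linearly independent, and the lemma follows.
\end{proof}

\subsection{Quantum Schubert cells and quantum matrices}

Let $\mathcal{R}=\bigoplus_{m\geq0}V_\hbar(m\delta)^*\subset\cO_\hbar(G)$ be the graded algebra of matrix coefficients whose column is a highest weight vector of weight $m\delta$. The annihilators of the Demazure submodules attached to $w$ form an ideal $J_w$ of $\mathcal{R}$ \cite{Jo}. Quantum and classical Demazure modules have the same character \cite{Ka}. Thus $\mathcal{R}/J_w$ is free over $\IC[[\hbar]]$, and reduces to the homogeneous coordinate ring of the closure of $X_w$ in $\mathbb{P}(V(\delta))$. In this closure, $X_w$ is the locus $\bar\Delta_{w\delta,\delta}\neq0$.

Modulo $\hbar^k$ every inner derivation of $\mathcal{R}/J_w$ is nilpotent, so the powers of $\Delta_{w\delta,\delta}$ form an Ore set. Localising, taking the part of degree zero, and passing to the limit over $k$ gives an $H$-equivariant quantisation $\cO_\hbar(X_w)$ of $(X_w,\pi_w)$. This is the {\it quantum Schubert cell}. For its description by root vectors, see \cite{DP,Ya}.

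The algebra $\cO_\hbar(M_{m,n})$ of {\it quantum matrices} is the completion of the algebra generated by $X_{ij}$, $1\leq i\leq m$, $1\leq j\leq n$, subject to
\begin{equation}\label{eq-qmat}
\begin{aligned}
X_{ij}X_{il}&=qX_{il}X_{ij}, & X_{ij}X_{kj}&=qX_{kj}X_{ij},\\
X_{il}X_{kj}&=X_{kj}X_{il}, &\qquad X_{ij}X_{kl}-X_{kl}X_{ij}&=(q-q^{-1})X_{il}X_{kj},
\end{aligned}
\end{equation}
for $i<k$ and $j<l$. It quantises the Poisson structure $\pi_{m,n}$ on $m\times n$ matrices given by
$$
\{x_{ij},x_{kl}\}=\big(\sgn(k-i)+\sgn(l-j)\big)\,x_{il}x_{kj}.
$$

\subsection{Identification with the canonical quantisations}

\begin{thm}\label{thm-main}
Let $Q$ be any quantisation map, for instance the one of Theorem \ref{thm-KY}. For every connected complex semisimple group $G$, every element $w$ of its Weyl group, and all $m,n\geq1$, one has
$$
Q(\hbar\pist)=[\cO_\hbar(G)],\qquad Q(\hbar\pi_w)=[\cO_\hbar(X_w)],\qquad Q(\hbar\pi_{m,n})=[\cO_\hbar(M_{m,n})].
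$$
\end{thm}
\begin{proof}
We apply Theorem \ref{thm-crit}. The group $\Pic(G)$ is finite, and $X_w$ and $M_{m,n}$ are affine spaces. The $T$-leaves of $G$ and $X_w$ are attracting by Propositions \ref{pro-G} and \ref{pro-Xw}. By \cite[Section 3]{BGY}, $(M_{m,n},\pi_{m,n})$ is isomorphic, up to a non-zero factor in the bracket, to the open Schubert cell of a Grassmannian, and hence to a cell $X_w$ for $SL_{m+n}$. The torus acts by rescaling rows and columns. So the $T$-leaves of $M_{m,n}$ are attracting as well. Condition (a) holds in all three cases, and it remains to check (b).

Let $G$ be simply connected, and take a reduced word of the longest element, of length $l$. Consider the $2l+\dim H=\dim G$ quantum minors
$$
\Delta_{w_k\delta,\delta},\qquad\Delta_{\delta,w_k\delta}\quad(1\leq k\leq l),\qquad\Delta_{\omega_i,\omega_i}\quad(1\leq i\leq\dim H).
$$
They are $T$-eigenvectors, and by \eqref{eq-BZ} any two commute up to a power of $q$. At $n_-hn_+\in N_-HN_+$, their reductions take the values
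$$
h^\delta\,\bar\Delta_{w_k\delta,\delta}(n_-),\qquad h^\delta\,\bar\Delta_{\delta,w_k\delta}(n_+),\qquad h^{\omega_i}.
$$
These functions are algebraically independent by Lemma \ref{lem-indep} and its transpose. For $G/Z$, we use the $|Z|$-th powers of the same minors.

For $X_w$, take a reduced word of $w$, of length $l=\dim X_w$, and the elements
$$
\Delta_{w_k\delta,\delta}\,\Delta_{w\delta,\delta}^{-1}\in\cO_\hbar(X_w),\qquad0\leq k\leq l-1 .
$$
They are $T$-eigenvectors and commute up to powers of $q$, by \eqref{eq-BZ}. Their reductions generate the same field as the ratios $\bar\Delta_{w_k\delta,\delta}/\bar\Delta_{\delta,\delta}$, $1\leq k\leq l$. The points $p(t)B$ lie in the closure of $X_w$, and $\bar\Delta_{\delta,\delta}(p(t))=1$. So these ratios are algebraically independent on $X_w$ by Lemma \ref{lem-indep}.

For $M_{m,n}$, let $Y_{ij}$ be the quantum minor of size $\min(i,j)$ with consecutive rows ending at $i$ and consecutive columns ending at $j$. These $mn$ minors are $T$-eigenvectors. They form a weakly separated family, so any two commute up to a power of $q$ \cite{Sc}. In the lexicographic order of the indices, $x_{ij}$ is the last variable on which the reduction of $Y_{ij}$ depends. Hence the reductions are algebraically independent.
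\end{proof}

\begin{cor}\label{cor-matrices}
Let $\star$ be Kontsevich's star product for $\pi_{m,n}$, normalised as in {\rm (Q1)}. There are $c_{ij}\in1+\hbar\IC[[\hbar]]$ such that the elements $X_{ij}=c_{ij}x_{ij}$ satisfy the relations \eqref{eq-qmat} for $\star$, with $q=e^\hbar$.
\end{cor}
\begin{proof}
Let $\cA=(\cO(M_{m,n})[[\hbar]],\star)$. Kontsevich's formula commutes with linear changes of coordinates, so the torus $T$ rescaling rows and columns acts on $\cA$. By Theorem \ref{thm-main} there is an equivalence $\phi:\cO_\hbar(M_{m,n})\to\cA$. The weight space of $x_{ij}$ in $\cO(M_{m,n})$ is a line, so it suffices to make $\phi$ equivariant.

Suppose that $\phi$ is equivariant modulo $\hbar^k$, where $k\geq1$. Let $v$ be the vector field such that $v(x_{ij})$ is the coefficient of $\hbar^k$ in $\phi(X_{ij})$. For $t\in T$ one has $t\phi t^{-1}\phi^{-1}=\exp(\hbar^kD_t)$, where $D_t$ is a derivation of $\cA$ reducing to $t\cdot v-v$. The reductions of derivations of $\cA$ form a vector space, which therefore contains every component of $v$ of non-zero weight. Let $D$ be a derivation reducing to the sum of these components. Then $\exp(-\hbar^kD)\circ\phi$ is equivariant modulo $\hbar^{k+1}$. These corrections converge to an equivariant equivalence.
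\end{proof}

\begin{rem}
Theorem \ref{thm-main} extends to the multiparameter versions of these algebras. Replacing $\pi$ by $\pi+\beta_X$, with $\beta\in\wedge^2\ft$, composes the anchor with a vector bundle automorphism of $A$, so the $T$-leaves remain attracting. On the quantum side, one multiplies the product of two elements of weights $\mu,\mu'$ by $e^{\hbar\beta(\mu,\mu')/2}$. This preserves (a), and it preserves (b) because the elements used above are $T$-eigenvectors.
\hfill$\diamond$
\end{rem}

\begin{thebibliography}{99}

\bibitem{BPP} P. Banks, E. Panzer and B. Pym, {\it Multiple zeta values in deformation quantization}, Invent. Math. 222 (2020), 79--159.

\bibitem{BZ} A. Berenstein and A. Zelevinsky, {\it Quantum cluster algebras}, Adv. Math. 195 (2005), 405--455.

\bibitem{BGY} K. A. Brown, K. R. Goodearl and M. Yakimov, {\it Poisson structures on affine spaces and flag varieties. I. Matrix affine Poisson space}, Adv. Math. 206 (2006), 567--629.

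\bibitem{DP} C. De Concini and C. Procesi, {\it Quantum Schubert cells and representations at roots of $1$}, in: Algebraic groups and Lie groups, Cambridge Univ. Press, 1997, 127--160.

\bibitem{Dr} V. G. Drinfeld, {\it Quantum groups}, Proceedings of the ICM (Berkeley, 1986), 798--820.

\bibitem{GY} K. R. Goodearl and M. Yakimov, {\it Poisson structures on affine spaces and flag varieties. II}, Trans. Amer. Math. Soc. 361 (2009), 5753--5780.

\bibitem{Gr} A. Grothendieck, {\it On the de Rham cohomology of algebraic varieties}, Publ. Math. IH\'ES 29 (1966), 95--103.

\bibitem{HKKR} T. Hoffmann, J. Kellendonk, N. Kutz and N. Reshetikhin, {\it Factorization dynamics and Coxeter--Toda lattices}, Comm. Math. Phys. 212 (2000),297--321.

\bibitem{Jo} A. Joseph, {\it Quantum groups and their primitive ideals}, Springer, 1995.

\bibitem{Ka} M. Kashiwara, {\it The crystal base and Littelmann's refined Demazure character formula}, Duke Math. J. 71 (1993), 839--858.

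\bibitem{K1} M. Kontsevich, {\it Deformation quantization of Poisson manifolds}, Lett. Math. Phys. 66 (2003), 157--216.

\bibitem{K2} M. Kontsevich, {\it Deformation quantization of algebraic varieties}, Lett. Math. Phys. 56 (2001), 271--294.

\bibitem{LMa} J.-H. Lu and M. Matviichuk, {\it Deformations of $\mathbb{T}$-log-symplectic log-canonical Poisson structures and symmetric Poisson CGL extensions}, preprint, 2025.

\bibitem{LMo} J.-H. Lu and V. Mouquin, {\it On the $T$-leaves of some Poisson structures on products of flag varieties}, Adv. Math. 306 (2017), 1209--1261.

\bibitem{MPS1} M. Matviichuk, B. Pym and T. Schedler, {\it A local Torelli theorem for log symplectic manifolds}, preprint, 2020.

\bibitem{MPS2} M. Matviichuk, B. Pym and T. Schedler, {\it Creating quantum projective spaces by deforming $q$-symmetric algebras}, preprint, 2024.

\bibitem{Sc} J. Scott, {\it Quasi-commuting families of quantum minors}, J. Algebra 290 (2005), 204--220.

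\bibitem{Ya} M. Yakimov, {\it Invariant prime ideals in quantizations of nilpotent Lie algebras}, Proc. London Math. Soc. 101 (2010), 454--476.

\bibitem{Ye1} A. Yekutieli, {\it Deformation quantization in algebraic geometry}, Adv. Math. 198 (2005), 383--432; erratum, Adv. Math. 217 (2008), 2897--2906.

\bibitem{Ye2} A. Yekutieli, {\it Deformations of affine varieties and the Deligne crossed groupoid}, J. Algebra 382 (2013), 115--143.

\end{thebibliography}

\end{document}
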